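\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{hyp}[theo]{Hypothesis}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbf E}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\LL}{\mathsf L}
\newcommand{\sm}{\mathsf s}
\newcommand{\te}{\widetilde\epsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}

\title{Tunnel effect for Kramers-Fokker-Planck operators in the
thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

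\begin{document}
\maketitle

\begin{abstract}
We study the Kramers-Fokker-Planck operator of a lattice of bistable
particles, with a weak coupling that need not decrease with the
temperature. Its exponentially small eigenvalues are shown to be
asymptotic to those of a kinetic Ising model whose rates obey the
Eyring-Kramers law, and the two semigroups are close in norm for large
times. All estimates are uniform in the number of particles. For wells
of unequal depth we deduce an explicit formula for the spectral gap.
\smallskip\par
\centerline{\bf R\'esum\'e}
\smallskip\par
Nous \'etudions l'op\'erateur de Kramers-Fokker-Planck d'un r\'eseau de
particules bistables faiblement coupl\'ees. Ses valeurs propres
exponentiellement petites sont \'equivalentes \`a celles d'un mod\`ele
d'Ising cin\'etique dont les taux suivent la loi d'Eyring-Kramers,
uniform\'ement en le nombre de particules. Pour des puits de profondeurs
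diff\'erentes, nous en d\'eduisons une formule explicite pour le trou
spectral.
\end{abstract}

\noindent{\bf Mathematics Subject Classification}: 35P15, 35Q84, 47B44,
81Q20, 82C20, 82C31

\tableofcontents

\section{Introduction}

In this paper we ask whether the tunneling asymptotics of H\'erau,
Hitrik and Sj\"ostrand \cite{HHS1} for the Kramers-Fokker-Planck operator
\begin{equation}\label{P}
P=-y\cdot\partial_x+V'(x)\cdot\partial_y
+\gamma(y-h\partial_y)\cdot\partial_y
\end{equation}
survive when the number of particles tends to infinity at a fixed small
temperature $h$. Here $\gamma>0$ is the friction, and $P$ acts in
$L^2(\mu)$, where $\mu$ is the probability measure proportional to
$e^{-\phi/h}dxdy$ and $\phi=y^2/2+V(x)$. (The operator of \cite{HHS1},
with semiclassical parameter $2h$, is unitarily equivalent to $2hP$.)

For a potential with two minima and one saddle point, \cite{HHS1} gives
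the asymptotic expansion of the first non-zero eigenvalue. This was
extended to several wells in \cite{HHS2}, and to more general operators
by Bony, Le Peutrec and Michel \cite{BLM}. See \cite{LRS} for transition
times and \cite{BEGK,BGK,HKN} for the overdamped dynamics. Such results
support the common practice of replacing the Langevin dynamics of a
material by jumps between the minima of $V$, at the rates given by
Kramers' formula \cite{Kr}. But they are proved for $h\to0$ in a fixed
dimension, while for a material the limit of large size comes first.

Three things go wrong in that limit, even for $N$ independent particles.
When $N\gg1/h$, the harmonic approximation no longer gives the Gibbs
measure of a well. When $N$ is exponentially large, a typical
configuration has many particles on top of their barriers. The $2^N$
tunneling eigenvalues then also overlap the rest of the spectrum, so
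there is no spectral projection of the kind on which
\cite{HHS1,HHS2,BLM} are based.

Eyring-Kramers laws that are uniform in the dimension, or hold in
infinite dimension, are known for overdamped fields in a bounded domain
and their discretizations \cite{BBM,BG,DL,BD}. There the number of wells
stays bounded. The semiclassical analysis of lattice systems in large
dimension gives precise results in the presence of a single well, see
\cite{Hel,BJS}. For weakly coupled bistable particles, Berglund,
Fernandez and Gentz \cite{BFG} described the critical points and the
analogy with the Glauber dynamics, with transition times on the
logarithmic scale for fixed $N$. Braun, Duong and Ortner \cite{BDO}
took the thermodynamic limit of the harmonic rate formula for a crystal
defect, which amounts to letting $h\to0$ first. We know of no
Eyring-Kramers law with errors uniform in the volume for a diffusion
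whose number of wells grows exponentially with the volume, even in the
overdamped case.

We shall prove such a law for
\begin{equation}\label{V}
V(x)=\sum_{i\in\Lambda}U(x_i)+\epsilon\sum_{i\in\Lambda}W_i(x),
\qquad x_i\in\R^n .
\end{equation}
Here $\Lambda\subset\mathbf Z^d$ is any finite set, $U$ is a double well
potential, the $W_i$ are bounded interactions of finite range, and
$|\epsilon|\le\epsilon_0$, with $\epsilon_0$ independent of $h$ and
$\Lambda$. The minima $x_\sigma$ of $V$ are indexed by
$\sigma\in\{+,-\}^\Lambda$. Let $\sigma^i$ be obtained from $\sigma$ by
changing the sign at $i$, and let $x_\tau$ be the saddle point between
$x_\sigma$ and $x_{\sigma^i}$. Kramers' rate for this transition is
\begin{equation}\label{EK}
k_i(\sigma)=\frac{\kappa_\tau}{2\pi}
\Big(\frac{\det V''(x_\sigma)}{|\det V''(x_\tau)|}\Big)^{1/2}
e^{-(V(x_\tau)-V(x_\sigma))/h},
\end{equation}
where $\kappa_\tau>0$ and $-\kappa_\tau(\kappa_\tau+\gamma)$ is the
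negative eigenvalue of $V''(x_\tau)$. Given $K\ge1$ and $\delta>0$, we
construct a reversible spin flip generator
\begin{equation}\label{G}
\cG g(\sigma)=\sum_{i\in\Lambda}c_i(\sigma)(g(\sigma)-g(\sigma^i)),
\qquad c_i(\sigma)=k_i(\sigma)(1+\OO(h)).
\end{equation}
Our main result says that the $k$th eigenvalues of $P$ and $\cG$ satisfy
\[
\lambda_k(P)=(1+\OO(h^K))\,\lambda_k(\cG)
\]
as soon as one of them is at most $e^{-\delta/h}$, uniformly in $k$,
$\epsilon$ and $\Lambda$. Moreover, after a natural identification,
$e^{-tP}$ and $e^{-t\cG}$ differ by $\OO(h^K)$ in norm for all
$t\ge e^{\delta/h}$. The precise statement is Theorem \ref{main}.

No mixing assumption is made on the spin system. Its inverse
temperature is of the order of $\epsilon/h$, which is unrestricted, and
the $W_i$ need not be translation invariant. Thus phase coexistence,
critical points and disorder are allowed. When the well $+$ of $U$ is
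higher than the well $-$, we also compute the spectral gap. Identifying
$\sigma$ with the set $A$ of its $+$ sites, we get in Theorem \ref{gap}
\[
\lambda_1(P)=(1+\OO(h))\min_{\emptyset\ne A\subset\Lambda}\
\sum_{i\in A}k_i(A),
\]
again uniformly in $\Lambda$. For wells of equal depth we do not compute
the gap of $\cG$. We do not treat strong or unbounded interactions, and
our $\epsilon_0$ depends on $K$ and $\delta$.

The main idea is to attach a random sign to each particle, with a
probability that solves $Pu=0$ approximately near every saddle point at
which that particle crosses its barrier. Conditionally on the signs,
$\mu$ becomes a weakly coupled measure with one well, whatever the phase
of the spin system. This allows us to intertwine $P$ and $\cG$ up to an
error that is measured by their Dirichlet forms, and is therefore
insensitive to the volume.

Several tools come from earlier work. The error function quasimodes and
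the equation for their argument are those of \cite{BEGK,LM,BLM}. The use
of velocity reversal to get real eigenvalues is from \cite{HHS2}, and is
related to the theory of spectrum of positive type \cite{LMM}. The
splitting into local Poincar\'e inequalities and differences of means is
in the spirit of \cite{MS}. We also use H\'erau's regularization method
\cite{Her} and Dobrushin's contraction method \cite{Do,Fo,Wu}.

The paper is organized as follows.

\smallskip\noindent
In Section \ref{dim} we prove estimates for $P$ which do not depend on
the dimension, including a substitute for the min-max principle.

\smallskip\noindent
In Section \ref{geo} we state the hypotheses and construct a reaction
coordinate for each particle.

\smallskip\noindent
In Section \ref{cond} we introduce the signs and study the conditional
measures.

\smallskip\noindent
In Section \ref{lap} we compute the rates by a Laplace method for
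quotients of integrals.

\smallskip\noindent
In Section \ref{inter} we prove the intertwining estimate, which is the
central step.

\smallskip\noindent
In Section \ref{asy} we deduce the main theorem, and in Section
\ref{uneq} the formula for the spectral gap.

\section{Estimates independent of the dimension}\label{dim}

In this section $V$ is any smooth potential with bounded derivatives of
order $\ge2$ and $\liminf_{x\to\infty}x\cdot V'(x)/|x|^2>0$. The
constants depend only on $\gamma$ and on $\sup\|V''\|$, the norm being
the Euclidean operator norm.

The closure of $P$ from $C_0^\infty$ is maximal accretive
(\cite[Section 3]{HHS1}, \cite{HN}), and $e^{-tP}$ is the Markov
semigroup of the Langevin equation. We have $P^*=JPJ$, where
$Ju(x,y)=u(x,-y)$. Integration by parts gives the supersymmetric form
\begin{equation}\label{susy}
(Pf|u)=h\int \mathsf A\nabla f\cdot\nabla\overline u\,d\mu,\qquad
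\mathsf A(\xi,\eta)=(\eta,\gamma\eta-\xi).
\end{equation}
Put
\[
\cD(u)=h\|\nabla u\|^2,\qquad [u,v]=(Ju|v).
\]
Then $P$ is symmetric for the Hermitian form $[\cdot,\cdot]$. By the
Gaussian Poincar\'e inequality in $y$,
\begin{equation}\label{acc}
2\Re(Pu|u)=2\gamma h\|\nabla_yu\|^2\ge\frac\gamma2\|u-Ju\|^2
=\gamma(\|u\|^2-[u,u]).
\end{equation}

\begin{lemma}\label{reg}
The following estimates hold for $P$, and likewise for $P^*$:
\begin{gather}
\cD(e^{-tP}u)\le e^{Ct}\cD(u),\qquad
\cD(e^{-P}u)\le C(\|u\|^2-\|e^{-P}u\|^2),\label{reg1}\\
\int_1^\infty\cD(e^{-tP}u)\,dt\le C\|u\|^2,\label{reg2}\\
(\|u\|^2-\|e^{-P}u\|^2)+\|u-e^{-P}u\|^2+\|u-Ju\|^2\le C\cD(u).
\label{reg3}
\end{gather}
\end{lemma}

\begin{proof}
By density we may take $u\in C_0^\infty$ real. Then $u_t=e^{-tP}u$ has
bounded derivatives, and
\[
(\partial_t+P)\nabla_yu_t=\nabla_xu_t-\gamma\nabla_yu_t,\qquad
(\partial_t+P)\nabla_xu_t=-V''\nabla_yu_t .
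\]
This gives the first estimate. Let $a=h\|\nabla_yu_t\|^2$,
$b=h(\nabla_yu_t|\nabla_xu_t)$ and $c=h\|\nabla_xu_t\|^2$. Following
\cite{Her}, put $f(t)=2ta-t^2b+t^3c/6$. The underlying quadratic form is
positive definite for $t>0$, so the terms containing $P$ give a
non-positive contribution to $f'$. Hence for $t\le1$,
\[
f'\le-t^2c/2+Ct\sqrt{ac}+Ca\le C'a .
\]
Since $\partial_t\|u_t\|^2=-2\gamma a$, we get the second estimate in
\eqref{reg1}. Applying it to $u_t$ and integrating gives \eqref{reg2}.
Finally \eqref{reg3} follows from \eqref{susy}, \eqref{acc},
\eqref{reg1} and the identity
$\|u-u_1\|^2=\int_0^1(Pu_t|u-u_1)dt$.
\end{proof}

The embedding $H^1(\mu)\subset L^2(\mu)$ is compact, so $e^{-P}$ is
compact. Therefore $P$ has discrete spectrum, with finitely many
eigenvalues in each half plane $\Re\zeta\le C$. Let $\cF_\lambda$ be the
spectral subspace associated with $\Re\zeta\le\lambda$.

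\begin{prop}\label{krein}
The eigenvalues of $P$ with real part $<\gamma/2$ are real and
semisimple. Let $0\le\lambda\le\gamma/4$.

\noindent{\rm a)} For $u\in\cF_\lambda$ we have
$\|Pu\|\le\lambda(1+C\lambda)\|u\|$ and $\cD(u)\le C\lambda\|u\|^2$.

\noindent{\rm b)} If $\mathcal W$ is a subspace of the domain of $P$ and
\begin{equation}\label{count}
[(P-\lambda)u,u]+\frac2\gamma\|(P-\lambda)u\|^2<0,\qquad
0\ne u\in\mathcal W,
\end{equation}
then $\dim\cF_\lambda\ge\dim\mathcal W$.
\end{prop}

\begin{proof}
If $Pu=\zeta u$, $u\ne0$ and $\Re\zeta<\gamma/2$, then $[u,u]>0$ by
\eqref{acc}. Since $\zeta[u,u]=[Pu,u]$ is real, so is $\zeta$. There is
no Jordan block, since $u=(P-\zeta)v$ would give $[u,u]=0$.

a) It follows that $[\cdot,\cdot]$ is a scalar product on $\cF_\lambda$,
for which $P$ is selfadjoint with spectrum in $[0,\lambda]$. For
$v=e^{tP}u$, \eqref{acc} gives
\[
\partial_t(e^{-\gamma t}\|v\|^2)\ge-\gamma e^{-\gamma t}[v,v]
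\ge-\gamma e^{(2\lambda-\gamma)t}[u,u].
\]
Integrating over $t\ge0$, we get
$[u,u]\le\|u\|^2\le(1-2\lambda/\gamma)^{-1}[u,u]$. This gives the bound
on $Pu$, and also $\|e^Pu\|^2\le(1+C\lambda)\|u\|^2$. Then apply
\eqref{reg1} to $e^Pu$.

b) Otherwise some $u\ne0$ in $\mathcal W$ is orthogonal to
$J\cF_\lambda$, which is the corresponding spectral subspace of $P^*$.
Then $u_t=e^{-t(P-\lambda)}u$ and $v_t=(P-\lambda)u_t$ decay
exponentially. We have $\partial_t[v_t,u_t]=-2[v_t,v_t]$, and
$\partial_t\|v_t\|^2\le\gamma[v_t,v_t]$ by \eqref{acc}. (In integrated
form these relations extend by density from the domain of $P^2$.) Hence
\[
[v_0,u]=2\int_0^\infty[v_t,v_t]\,dt\ge-\frac2\gamma\|v_0\|^2,
\]
which contradicts \eqref{count}.
\end{proof}

Since $P$ is real, we only use real functions from now on.

\section{Geometric constructions}\label{geo}

\begin{hyp}\label{hyp}
The potential has the form \eqref{V}. The function $U$ is smooth,$\partial^\alpha U=\OO(1)$ for $|\alpha|\ge2$, and
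$x\cdot U'(x)\ge|x|^2/C$ for large $x$. It has exactly three critical
points, all non-degenerate: two minima $a_\pm$ and a point $a_0$ of index
one. We normalize by $U(a_0)=0$. Each $W_i$ is smooth, depends only on
the $x_j$ with $|j-i|_\infty\le r_0$, and satisfies
$|\partial^\alpha W_i|\le C_{|\alpha|}$ for all $\alpha$.
\end{hyp}

Fix an integer $K\ge1$ and $\delta>0$. From now on constants may depend
on $U,\gamma,d,r_0$, the $C_{|\alpha|}$, $K$ and $\delta$. They never
depend on $\Lambda$, $\epsilon$, $h$, sites or signs, and $\epsilon$,
$h$ are always taken small enough. We write $\te$ for any quantity
bounded by $C(|\epsilon|^{1/2}+h)$.

We take $r_0\ge1$ and use the distance $|i-j|=|i-j|_\infty/(2r_0)$, with
balls $Q(i,r)\subset\Lambda$. Only sites at distance $\le1$ interact,
and $\|V''\|\le C$. Write $z_i=(x_i,y_i)$, $\nabla_i=\partial_{z_i}$,
$\phi_0(z_i)=y_i^2/2+U(x_i)$ and $\widehat a_\bullet=(a_\bullet,0)$.

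Let $\cA_i$ be the class of functions of $z$ such that
\[
|\partial^\alpha f|\le C_{|\alpha|}e^{-r_i(\alpha)/C_{|\alpha|}}
\quad\text{for all }\alpha,
\]
where $r_i(\alpha)$ is the largest distance from $i$ to a site occurring
in $\alpha$. For such $f$ the sums
$\sum_{|\alpha|=k}\sup|\partial^\alpha f|$ are uniformly bounded.

\subsection{Critical points}

At a critical point of $V$ we have $U'(x_j)=\OO(\epsilon)$ for all $j$.
By the contraction principle in $\ell^\infty$, the critical points
$x_\tau$ are indexed by $\tau\in\{+,-,0\}^\Lambda$, with
$x_{\tau,j}=a_{\tau_j}+\OO(\epsilon)$. The index of $x_\tau$ is the
number of zeros in $\tau$. If $\tau_j=\tau_j'$, the equations give
$|x_{\tau,j}-x_{\tau',j}|\le C|\epsilon|\max_{k\in Q(j,1)}
|x_{\tau,k}-x_{\tau',k}|$. Hence
\begin{equation}\label{crit}
|x_{\tau,j}-x_{\tau',j}|\le Ce^{-r}\quad\text{if }\tau=\tau'
\text{ on }Q(j,r).
\end{equation}
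Put $z_\tau=(x_\tau,0)$, and let $z^0_\tau$ be its value for
$\epsilon=0$.

From now on $\sigma\in\{+,-\}^\Lambda$, while $\tau$ denotes an
\emph{edge}, that is, a configuration with exactly one zero, at the site
$i=i(\tau)$. Replacing this zero by $\pm$ gives the end points
$\tau^\pm$.

\subsection{Formal solutions at a saddle point}

Let $\Phi(t)=(2\pi)^{-1/2}\int_{-\infty}^te^{-s^2/2}ds$. For any function
$\ell$,
\begin{equation}\label{rho}
P\,\Phi(\ell/\sqrt h)=(2\pi h)^{-1/2}e^{-\ell^2/2h}\rho(\ell),\qquad
\rho(\ell)=P\ell+\gamma\ell|\nabla_y\ell|^2 .
\end{equation}
As in \cite{BLM} we solve $\rho(\ell)=0$ formally at $z_\tau$. Give
weight $1$ to the components of $w=z-z_\tau$ and weight $2$ to $h$, and
look for $\ell=\eta\cdot w+\ell^{(2)}+\dots+\ell^{(N)}$, with
$\ell^{(k)}$ of weight $k$. From now on
\[
N=2K+2d .
\]
Let $F$ be the linearization at $z_\tau$ of the vector field
$(y,-V'(x)-\gamma y)$. The equation of weight $1$ is
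${}^tF\eta=\kappa\eta$ with $\kappa=\gamma\,\eta_y\cdot\eta_y$. It is
solved by
\[
\kappa=\kappa_\tau,\qquad \eta_x=(\kappa+\gamma)\eta_y,\qquad
V''(x_\tau)\eta_y=-\kappa(\kappa+\gamma)\eta_y,\qquad
|\eta_y|^2=\kappa/\gamma .
\]
Then $\eta\cdot\phi''(z_\tau)^{-1}\eta=-1$, so
$\det(\phi''+t\,\eta\otimes\eta)=(1-t)\det\phi''$ at $z_\tau$. Since
$\phi''(z_\tau)$ has only one negative eigenvalue,
\begin{equation}\label{hess}
\phi''(z_\tau)+2\eta\otimes\eta>0,\qquad
\det(\phi''(z_\tau)+2\eta\otimes\eta)=|\det V''(x_\tau)| .
\end{equation}

The equation of weight $k\ge2$ is
\begin{equation}\label{transp}
(\kappa-\widetilde Fw\cdot\partial_w-\gamma h\Delta_y)\ell^{(k)}=f_k,
\qquad\widetilde Fw=Fw-2\gamma(\eta\cdot w)(0,\eta_y),
\end{equation}
where $f_k$ is determined by the terms of lower weight. We have
${}^t\widetilde F\eta=-\kappa\eta$ and $\widetilde F=F$ on $\eta^\perp$,
so the spectrum of $\widetilde F$ lies in the open left half plane. Thus
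$\kappa-\widetilde Fw\cdot\partial_w$ has the inverse
$f\mapsto\int_0^\infty e^{-\kappa t}f(e^{t\widetilde F}w)dt$. As
$\Delta_y$ lowers the degree in $w$, \eqref{transp} has a unique
solution.

Write the resulting polynomial as $\ell=q_\tau(z-z_\tau^0;h)$. For
$\epsilon=0$ it is a fixed polynomial $q^0$ in the variables of the site
$i=i(\tau)$. The sign of $\eta$ is fixed below for $\epsilon=0$, and
then by continuity. Let $\|q\|_1$ be the sum of the absolute values of
the coefficients of $q$.

\begin{lemma}\label{poly}
We have $\|q_\tau-q^0\|_1\le C|\epsilon|$. The terms of $q_\tau$
involving a site outside $Q(i,r)$ have total norm $\le Ce^{-r}$. If
$\tau'=\tau$ on $Q(i,2r)$, then $\|q_\tau-q_{\tau'}\|_1\le Ce^{-r}$.
\end{lemma}

\begin{proof}
As a polynomial in $(w,h)$, $\ell$ depends only on the array $\mathbf a$
of the derivatives of $V$ at $x_\tau$ of orders $2,\dots,N+1$. Each
entry involves sites at mutual distance $\le1$. If $\mathbf a^0$ is the
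array for $\epsilon=0$, then
$\|\mathbf a-\mathbf a^0\|_\infty=\OO(\epsilon)$.

For $\mathbf a=\mathbf a^0$, the matrices $F$ and $\widetilde F$ are
block diagonal, with three kinds of blocks. So $\kappa$ is a uniformly
isolated simple eigenvalue of ${}^tF$ in $\ell^1$, and
$\|e^{t\widetilde F}\|_{\ell^\infty\to\ell^\infty}\le Ce^{-t/C}$. Both
properties persist for complex arrays with
$\|\mathbf a-\mathbf a^0\|_\infty<1/C$. On polynomials of bounded
degree, the following operations are bounded for $\|\cdot\|_1$:
products, $\Delta_y$, $(f,g)\mapsto\nabla_yf\cdot\nabla_yg$, composition
with a matrix bounded on $\ell^\infty$, and the action of a vector field
whose components are bounded for $\|\cdot\|_1$. Hence $\ell$ is a
bounded holomorphic function of $\mathbf a$ in that ball. By Cauchy's
inequalities, the term of degree $m$ in its Taylor series in
$\mathbf a-\mathbf a^0$ has norm $\le C(C|\epsilon|)^m$.

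By induction on $m$ and on the weight, this term involves only the
variables, the signs $\tau_j$ and the entries of $\mathbf a$ in
$Q(i,m)$. Indeed, the only operation in the equations that brings in new
sites is the action of the part of $V'\cdot\partial_y$ coming from
$\mathbf a-\mathbf a^0$. It raises $m$ by one and has range one.

Together with \eqref{crit} and Cauchy's inequalities, this gives the
three assertions for the polynomial in $w$. They are preserved by the
translation by $z_\tau-z_\tau^0$, which is $\OO(\epsilon)$ in
$\ell^\infty$ and satisfies \eqref{crit}.
\end{proof}

\subsection{Global reaction coordinates}

The set $\{\phi_0<0\}\subset\R^{2n}$ has two components
$\Omega_\pm\ni\widehat a_\pm$, whose closures meet only at
$\widehat a_0$. Fix balls $B_\pm\subset\Omega_\pm$ centered at
$\widehat a_\pm$ on which $\phi_0$ is uniformly convex, and $b>0$ such
that
\[
\phi_0\le-2b\ \text{ on }B_\pm,\qquad
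\phi_0\ge\phi_0(\widehat a_\pm)+b\ \text{ on }\Omega_\pm\setminus B_\pm .
\]
If $U(a_+)\ne U(a_-)$, we also require $b\le|U(a_+)-U(a_-)|$.

Let $0<\beta\ll\min(b,\delta)$. We shall write
\[
\LL\ \text{ for a positive quantity }\le e^{C_0\beta/h},\qquad
\sm\ \text{ for a quantity of modulus }\le e^{-b/(C_0h)},
\]
where $C_0$ depends only on $d$ and may change from line to line. This
happens finitely many times, so we can fix $\beta$ so small that always
$\LL\sm=\sm$ and $\LL\le e^{\delta/2h}$. The upper bounds on $|\epsilon|$
and $h$ are chosen after $\beta$. Thus powers of $1/h$ and factors
$e^{\te/h}$ are absorbed in $\LL$.

\begin{prop}\label{ell}
There is a function $\ell^0\in C_0^\infty(\R^{2n})$ with $\pm\ell^0>0$
on $\Omega_\pm$ and
\begin{equation}\label{l0}
\phi_0+(\ell^0)^2\ge|z-\widehat a_0|^2/C,\qquad
\big|\tfrac12(\ell^0)^2-\max(-\phi_0,0)\big|\le\beta,
\end{equation}
and there are functions $\ell_i(z;h)$, $i\in\Lambda$, with the following
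properties.

\noindent{\rm a)} Both $\ell_i$ and $\rho(\ell_i)$ are polynomials in $h$
with coefficients in $\cA_i$, and $\nabla_j\ell_i=0$ for $|z_j|\ge C$.

\noindent{\rm b)}
$|\partial^\alpha(\ell_i-\ell^0(z_i))|\le\te\,e^{-r_i(\alpha)/C}$ for
$|\alpha|\le2$.

\noindent{\rm c)} For every edge with $i(\tau)=i$, we have
$\ell_i=q_\tau(z-z_\tau^0;h)$ near $z_\tau$. In particular, the Taylor
series of $\rho(\ell_i)$ at $z=z_\tau$, $h=0$ has no term of weight
$\le N$.
\end{prop}

\begin{proof}
By \eqref{hess}, the first inequality in \eqref{l0} holds near
$\widehat a_0$ for the function $q^0(z-\widehat a_0;0)$. With a suitable
sign of $\eta$, we therefore have $\pm q^0>\sqrt{-\phi_0}$ on
$\overline\Omega_\pm\setminus\{\widehat a_0\}$ near that point.

Let $\ell^*$ be $\pm\sqrt{-2\phi_0}$ on $\Omega_\pm$ and $0$ elsewhere.
Let $0\le\chi\le1$ be a cutoff equal to $1$ near $\widehat a_0$, with
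small support. Choose $\ell^\sharp\in C_0^\infty$ uniformly close to
$\ell^*$, with $\pm\ell^\sharp>\pm\ell^*$ on the disjoint compact sets
$\overline\Omega_\pm\cap\supp(1-\chi)$. Put
\[
\ell^0_h=\chi\,q^0(z-\widehat a_0;h)+(1-\chi)\ell^\sharp,\qquad
\ell^0=\ell^0_0 .
\]
Then $\ell^0$ is as close to $\ell^*$ as we wish, and
$\pm\ell^0>\sqrt{-\phi_0}$ on
$\overline\Omega_\pm\setminus\{\widehat a_0\}$. This gives \eqref{l0}.

Let $\theta\in C_0^\infty(\R^{2n};\R^{2n})$ be equal to
$z-\widehat a_\bullet$ near each of the three points
$\widehat a_\bullet$. Let $\chi_++\chi_-=1$ be a partition of unity,
constant outside a compact set, with $\chi_\pm=1$ near $\widehat a_\pm$.
Define
\[
\ell_i=\ell_h^0(z_i)+\sum_{\tau;\,i(\tau)=i}
\Big(\prod_{j\ne i}\chi_{\tau_j}(z_j)\Big)\,
(q_\tau-q^0)\big((\theta(z_j))_{j\in\Lambda};h\big).
\]
Then c) is clear. The sum is an average over $\tau$, and differentiating
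$\chi_{\tau_j}$ produces a difference with respect to $\tau_j$. By Lemma
\ref{poly}, each derivative $\partial^\alpha$ of the sum is therefore
both $\OO(\epsilon)$ and $\OO(e^{-r_i(\alpha)/2})$. This gives b) and the
assertions on $\ell_i$ in a). The coefficient of $\nabla_j$ in $P$ is
bounded, with all its derivatives, for $|z_j|\le C$. So the assertion on
$\rho(\ell_i)$ follows.
\end{proof}

\section{Conditional measures}\label{cond}

Put
\[
p_i^\pm=\Phi(\pm\ell_i/\sqrt h)=e^{-G(\pm\ell_i)/h},\qquad
G(t)=-h\log\Phi(t/\sqrt h),
\]
so that $p_i^++p_i^-=1$. We have $0\le G''\le1$. On bounded intervals,
$G'=\OO(1)$ and $G(t)=\frac12\min(t,0)^2+\OO(h\log\frac1h)$. By
\eqref{l0},
\begin{equation}\label{inwell}
p_i^\mp,\ G(\pm\ell_i),\ G'(\pm\ell_i)=\sm\quad\text{when }z_i\in B_\pm,
\end{equation}
whatever the other variables are. Introduce the measures
\[
\mu_\sigma=\Big(\prod_jp_j^{\sigma_j}\Big)\mu,\qquad
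\mu_\tau=\Big(\prod_{j\ne i(\tau)}p_j^{\tau_j}\Big)\mu
=\mu_{\tau^+}+\mu_{\tau^-},
\]
and let $\nu(\sigma)$ be the total mass of $\mu_\sigma$. Then $\nu$ is a
probability on $\{+,-\}^\Lambda$.

More generally, take signs $\sigma_j$ on a subset $S\subset\Lambda$, and
put $\phi_S=\phi+\sum_{j\in S}G(\sigma_j\ell_j)$. By Proposition
\ref{ell} and the bounds on $G'$, $G''$,
\begin{equation}\label{weak}
|\nabla_j^2\phi_S|\le C,\qquad
|\nabla_j\nabla_k\phi_S|\le\te\,e^{-|j-k|/C}\quad(j\ne k).
\end{equation}
Call a function on $\R^{2n}$ \emph{admissible} if it differs from
$\phi_0$ by at most $\te$ in $C^2$ norm. For the same reasons, if
$j\notin S$, then $\phi_S$ as a function of $z_j$ is admissible up to an
additive constant.

\subsection{One particle}

\begin{lemma}\label{one}
Let $m=e^{-\widetilde\phi/h}dz$ with $\widetilde\phi$ admissible, and let
$u_\pm$ be the $m$-average of $u$ over $B_\pm$. Then
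\begin{gather}
\int_{B_\pm}|u-u_\pm|^2dm\le Ch\int_{B_\pm}|\nabla u|^2dm,\label{one1}\\
\int u^2dm\le Ch\int|\nabla u|^2dm+C\sum_\pm m(B_\pm)u_\pm^2 .
\label{one2}
\end{gather}
\end{lemma}

\begin{proof}
The first estimate is the Poincar\'e inequality for a uniformly convex
potential on a ball. Choose a symmetric matrix $0<T\le1/2$ with
$\tr(T\phi_0''(\widehat a_0))<0$. Expanding
$\int|h\nabla u-uT\nabla\widetilde\phi|^2dm\ge0$ and integrating by
parts, we get
\[
h\int|\nabla u|^2dm\ge\int\Big(\frac{|\nabla\widetilde\phi|^2}{Ch}
-\tr(T\widetilde\phi'')\Big)u^2dm .
\]
The expression in parentheses is $\ge-C$ everywhere and $\ge1/C$ outside
$B_+\cup B_-$. Now use \eqref{one1}.
\end{proof}

Freeze the variables outside $S$. Let $\E$, $\Var$, $\Cov$ refer to the
probability proportional to $e^{-\phi_S/h}$ in the remaining variables.
An index $j\in S$ means that we integrate in $z_j$ only, conditionally on
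all other variables.

\begin{lemma}\label{site}
Let $j\in S$, $B=B_{\sigma_j}$ and $u_B=\E_j(1_Bu)/\E_j1_B$. Then
\begin{gather*}
\E_j\big((1+|z_j|^2)1_{z_j\notin B}\big)=\sm,\qquad\Var_j(z_j)\le Ch,\\
\E_j(1_B|u-u_B|^2)\le Ch\,\E_j|\nabla_ju|^2,\qquad
\E_j|u-u_B|^2\le\LL h\,\E_j|\nabla_ju|^2 .
\end{gather*}
\end{lemma}

\begin{proof}
Say $\sigma_j=+$. Let $\phi_+$ be $0$ on $\Omega_-$ and $\phi_0$
elsewhere. By \eqref{l0}, the conditional law of $z_j$ is proportional to
$m_+=e^{-\phi_+/h}dz$, up to a factor between $1/\LL$ and $\LL$. This
gives the first estimate. The third one follows from \eqref{one1} and
\eqref{inwell}, and these two imply the second.

For the last one it suffices to prove a Poincar\'e inequality for $m_+$
with constant $\LL$. Let $I=\int|\nabla u|^2dm_+$. Subtract a constant
so that $u$ has average zero on $B_+$ for $m=e^{-\phi_0/h}dz$. The
normalized density of $m$ on $B_+$ is $\OO(h^{-n})$. The set
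$\Omega=\{\phi_0<\beta\}$ is bounded, smooth and connected, and
$m_+\ge dz/\LL$ there. Hence the usual Poincar\'e inequality gives
$\int_\Omega u^2dz\le\LL I$. This bounds $\int_{\Omega_-}u^2dm_+$.

Let $\zeta$ be a fixed Lipschitz cutoff, equal to $1$ outside $\Omega_-$
and to $0$ on $\Omega_-\cap\{\phi_0\le-\beta\}\supset B_-$. On
$\supp\zeta$ we have $m\le\LL m_+$. So \eqref{one2} applied to $\zeta u$
gives
\[
\int_{\R^{2n}\setminus\Omega_-}u^2dm_+\le
\LL I+\LL\int_{\Omega_-}u^2dz\le\LL I .\qedhere
\]
\end{proof}

\subsection{Many particles}

Let $\Lip_jf=\sup|\nabla_jf|$, the supremum being taken over the
variables in $S$. The next lemma is a form of Dobrushin's argument
\cite{Do,Fo,Wu}.

\begin{lemma}\label{dob}
We have $\Var f\le2\sum_{j\in S}\E\Var_jf$. If moreover, for some
$i\in\Lambda$,
\begin{equation}\label{loc}
\Lip_jf\le Me^{-|i-j|/C},\qquad j\in S,
\end{equation}
there is a function $v$ with $\Lip_jv\le C'Me^{-|i-j|/C'}$ such that
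\[
\sum_j\E\Var_jv\le2\Var f,\qquad
\Cov(f,u)=\sum_j\E\Cov_j(v,u)\quad\text{for all }u .
\]
\end{lemma}

\begin{proof}
For $k\ne j$ we have
$\nabla_k\E_jf=\E_j\nabla_kf-h^{-1}\Cov_j(f,\nabla_k\phi_S)$. By
\eqref{weak} and the bound $\Var_j(z_j)\le Ch$,
\[
\Lip_k\E_jf\le\Lip_kf+\Theta_{kj}\Lip_jf,\qquad
\Theta_{kj}=\te\,e^{-|j-k|/C},
\]
while $\Lip_j\E_jf=0$. Let $\mathcal N=\sum_{j\in S}(1-\E_j)$, a bounded
selfadjoint operator. For $0<t<1/\#S$ we get, componentwise,
$\Lip((1-t\mathcal N)f)\le(1-t+t\Theta)\Lip f$. Hence
\[
\Lip(e^{-t\mathcal N}f)\le e^{-t(1-\Theta)}\Lip f,\qquad t\ge0 .
\]
The matrix $\Theta$ has norm $\le1/2$ on $\ell^\infty$, also with the
weights $e^{|i-j|/C'}$ for $C'$ large. So
$\Var(e^{-t\mathcal N}f)\le C(f,S)e^{-t}$ for Lipschitz $f$. Such
functions are dense, and the spectral theorem gives $\mathcal N\ge1/2$ on
functions of mean zero. This is the first assertion. For the others take
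$v=\mathcal N^{-1}(f-\E f)$, so that $\Lip v\le(1-\Theta)^{-1}\Lip f$.
\end{proof}

The Poincar\'e constant in Lemma \ref{site} is exponentially large. It
is essential that this loss is absent from the following estimate.

\begin{prop}\label{cov}
If $f$ satisfies \eqref{loc}, then $\Var f\le ChM^2$ and
\[
\Cov(f,u)^2\le C(\Var f+\sm M^2)\,
h\sum_{j\in S}e^{-h^2|i-j|}\,\E|\nabla_ju|^2 .
\]
\end{prop}

\begin{proof}
The first bound follows from Lemma \ref{dob} and
$\Var_jf\le Ch(\Lip_jf)^2$. Write
$\Cov_j(v,u)=\E_j((v-\E_jv)(u-u_B))$ and treat $B$ and its complement
separately. Lemma \ref{site} gives
\[
\Cov_j(v,u)^2\le C\big(\Var_jv+\sm\LL(\Lip_jv)^2\big)\,
h\,\E_j|\nabla_ju|^2 .
\]
We sum over $j$ by the Cauchy-Schwarz inequality with the weights
$e^{\pm h^2|i-j|}$. For $|i-j|\le h^{-2}$ we use
$\sum_j\E\Var_jv\le2\Var f$. For the other $j$ we use
$\Var_jv\le CM^2e^{-|i-j|/C}$.
\end{proof}

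\section{Asymptotics of the rates}\label{lap}

For an edge $\tau$ with $i=i(\tau)$, and $\sigma=\tau^\pm$, define
\begin{equation}\label{rates}
\Gamma_\tau=\gamma h\int|\nabla_yp_i^+|^2d\mu_\tau
=\frac\gamma{2\pi}\int|\nabla_y\ell_i|^2e^{-\ell_i^2/h}d\mu_\tau,\qquad
c_i(\sigma)=\frac{\Gamma_\tau}{\nu(\sigma)} .
\end{equation}
With these rates, the operator $\cG$ in \eqref{G} is selfadjoint in
$L^2(\nu)$. Its quadratic form is
\[
\cE(g)=\sum_\tau\Gamma_\tau\,dg(\tau)^2,\qquad
dg(\tau)=g(\tau^+)-g(\tau^-).
\]
We shall also need the function
\begin{equation}\label{varrho}
\varrho_\tau=\rho(\ell_i)+
\mathsf A\nabla\ell_i\cdot\nabla\sum_{j\ne i}G(\tau_j\ell_j).
\end{equation}
It is bounded, and $|\nabla_j\varrho_\tau|\le Ce^{-|i-j|/C}$.

\begin{prop}\label{laplace}
There is a uniform asymptotic expansion
\begin{equation}\label{exp}
c_i(\sigma)\sim k_i(\sigma)
\big(1+h\,\alpha_{i,1}(\sigma)+h^2\alpha_{i,2}(\sigma)+\dots\big),
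\end{equation}
with uniformly bounded coefficients. The prefactor in \eqref{EK} lies
between $1/C$ and $C$. Moreover
\begin{equation}\label{resid}
\int e^{-\ell_i^2/h}d\mu_\tau\le C\Gamma_\tau,\qquad
\int\varrho_\tau^2\,e^{-\ell_i^2/h}d\mu_\tau\le Ch^{N+1}\Gamma_\tau .
\end{equation}
\end{prop}

\begin{proof}
Neither $\Gamma_\tau$ nor $\nu(\sigma)$ has a uniform expansion, so we
interpolate between them. Let $\ell_{i,0}=\ell_i(\cdot\,;0)$ and
\begin{align*}
\psi_0(w)&=\Big(\phi+\sum_jG(\sigma_j\ell_j)\Big)(z_\sigma+w)
-V(x_\sigma),\\
\psi_1(w)&=\Big(\phi+\ell_{i,0}^2+\sum_{j\ne i}G(\sigma_j\ell_j)\Big)
(z_\tau+w)-V(x_\tau).
\end{align*}
For $0\le t\le1$ put $\psi=(1-t)\psi_0+t\psi_1$. Let
$\langle\cdot\rangle_t$ be the expectation for the probability
proportional to $e^{-\psi/h}dw$. Write $\psi=\psi^\circ+\psi^G$, where
$\psi^G$ collects the terms containing $G$.

The function $\psi^\circ$ is independent of $h$ and vanishes to second
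order at $0$. By \eqref{hess}, its Hessian $H_t$ at $0$ is a small
perturbation of a uniformly positive block diagonal matrix. So
$H_t^{-1}$ is bounded on $\ell^\infty$. Also
$\det H_0=\det V''(x_\sigma)$ and $\det H_1=|\det V''(x_\tau)|$.

\smallskip\noindent\emph{Moment bounds.}
The function $\psi$ satisfies \eqref{weak}, and $\nabla_j\psi(0)=\sm$.
When only the component $w_j$ is non-zero, we have
\[
\psi(w)-\psi(0)\ge|w_j|^2/C-h .
\]
It suffices to check this for $t=0,1$. For small $w_j$ it follows from
convexity and \eqref{inwell}. For the other $w_j$ it follows from
\eqref{l0} and the choice of $b$.

Turning on the other variables changes $\psi(w)-\psi(w)|_{w_j=0}$ by at
most $A_j|w_j|$, where $A_j=\te\sum_{k\ne j}e^{-|j-k|/C}|w_k|$. We bound
the normalizing integral in $w_j$ from below by restricting it to
$|w_j|\le\sqrt h$. For $C_1$ large, the conditional expectation of
$e^{|w_j|^2/C_1h}$ is then at most $Ce^{CA_j^2/h}$. The number
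$M=\max_j\langle e^{|w_j|^2/C_1h}\rangle_t$ is finite, by the quadratic
growth of $U$. H\"older's inequality gives $M\le CM^{1/2}$, so $M\le C$.
Thus
\begin{equation}\label{mom}
\langle|w_j|^k\rangle_t\le C_kh^{k/2},\qquad k\ge0 .
\end{equation}
By \eqref{inwell} and \eqref{mom}, each term $G(\sigma_j\ell_j)$ or
$G'(\sigma_j\ell_j)$ is $\OO(h^\infty)$ in every $L^p$, $p<\infty$, and
so is each component of $\nabla\psi^G$.

\smallskip\noindent\emph{Expansion of the moments.}
Let $k,l$ denote scalar coordinates. Integration by parts gives
$\langle f\partial_l\psi\rangle_t=h\langle\partial_lf\rangle_t$. For a
monomial $f$ we get
\[
\langle w_kf\rangle_t=\sum_l(H_t^{-1})_{kl}
\big(h\langle\partial_lf\rangle_t-\langle fr_l\rangle_t\big)
+\OO(h^\infty),\qquad r_l=\partial_l\psi^\circ-(H_tw)_l .
\]
The Taylor series of $r_l$ starts in degree $2$, and the suprema of its
derivatives of each order $\ge2$ have a uniformly bounded sum. Thus a
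moment of degree $m$ is expressed, with summable coefficients, by $h$
times moments of degree $m-2$ and by moments of degree $>m$. We iterate,
estimating the remainders by \eqref{mom}. It follows that each moment
has a uniform expansion in integer powers of $h$. In particular, third
moments are $\OO(h^2)$ and
$\langle w_kw_l\rangle_t=h(H_t^{-1})_{kl}+\OO(h^2)$. By Taylor's formula,
$\langle f\rangle_t$ has a uniform expansion for every $f\in\cA_i$.

\smallskip\noindent\emph{The quotient.}
By \eqref{crit}, $|z_{\tau,j}-z_{\sigma,j}|\le Ce^{-|i-j|}$. Hence the
derivatives of order $\ge2$ of $\psi_1^\circ-\psi_0^\circ$ satisfy the
bounds of the class $\cA_i$. For the same reason, the term of index $j$
in $\psi_1^G-\psi_0^G$ is bounded by
$Ce^{-|i-j|/C}(\sm+1_{|w_j|>1/C})$. So
$\langle\psi_1^G-\psi_0^G\rangle_t=\OO(h^\infty)$. Consequently
\[
\log\frac{\int e^{-\psi_1/h}dw}{\int e^{-\psi_0/h}dw}
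=-\frac1h\int_0^1\langle\psi_1-\psi_0\rangle_t\,dt
\]
has a uniform expansion. Its leading term is bounded and equals
\[
-\frac12\int_0^1\tr\big(H_t^{-1}(H_1-H_0)\big)dt
=-\frac12\log\frac{\det H_1}{\det H_0}.
\]
To get $c_i(\sigma)$, we multiply the quotient of the two integrals by
$e^{-(V(x_\tau)-V(x_\sigma))/h}$ and by
\[
\frac\gamma{2\pi}\big\langle|\nabla_y\ell_i|^2
e^{-(\ell_i^2-\ell_{i,0}^2)/h}\big\rangle_1 .
\]
The function in brackets belongs to $\cA_i$, is smooth in $h$, and equals
$|\eta_y|^2=\kappa_\tau/\gamma$ at $z=z_\tau$, $h=0$. This proves
\eqref{exp}. Since $(\ell_i^2-\ell_{i,0}^2)/h$ is bounded, it also gives
the first estimate in \eqref{resid}. The second one holds because
$\langle\varrho_\tau^2\rangle_1=\OO(h^{N+1})$, by Proposition \ref{ell}
and \eqref{mom}.
\end{proof}

\section{The intertwining estimate}\label{inter}

Define $R:L^2(\nu)\to L^2(\mu)$ by
\begin{equation}\label{R}
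Rg=\sum_\sigma g(\sigma)\prod_jp_j^{\sigma_j},\qquad\text{so that}\qquad
R^*u(\sigma)=\frac1{\nu(\sigma)}\int u\,d\mu_\sigma .
\end{equation}
These are conditional expectations, and hence contractions.

\begin{prop}\label{int}
For $g\in L^2(\nu)$ and $u\in H^1(\mu)$,
\begin{gather}
|((PR-R\cG)g|u)|\le Ch^K\cE(g)^{1/2}\cD(u)^{1/2},\label{int1}\\
\cD(Rg)\le C\cE(g),\qquad\cE(R^*u)\le\LL\cD(u),\label{int2}\\
\|g\|^2-\|Rg\|^2\le\LL\cE(g),\qquad
\|u\|^2-\|R^*u\|^2\le\LL\cD(u).\label{int3}
\end{gather}
\end{prop}

\begin{proof}
By density we may assume that $u\in C_0^\infty$. Since
$\nabla p_i^-=-\nabla p_i^+$,
\begin{equation}\label{grad}
\nabla Rg=\sum_\tau dg(\tau)\,\nabla p_{i(\tau)}^+
\prod_{j\ne i(\tau)}p_j^{\tau_j}.
\end{equation}
Hence \eqref{susy} gives
\[
(PRg|u)=\sum_\tau dg(\tau)I_\tau(u),\qquad
I_\tau(u)=h\int\mathsf A\nabla p_i^+\cdot\nabla u\,d\mu_\tau .
\]
By \eqref{susy}, \eqref{rho} and \eqref{varrho}, we also have
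\[
I_\tau(u)=\int F_\tau u\,d\mu_\tau,\qquad
F_\tau=(2\pi h)^{-1/2}e^{-\ell_i^2/2h}\varrho_\tau .
\]
Put
\[
\cD_\tau(u)=h\sum_je^{-h^2|i-j|}\int|\nabla_ju|^2d\mu_\tau .
\]
For fixed $i$, the measures $\mu_\tau$ with $i(\tau)=i$ add up to $\mu$.
Therefore
\begin{equation}\label{sumD}
\sum_\tau\cD_\tau(u)\le Ch^{-2d}\cD(u).
\end{equation}
In the next three steps we fix the edge $\tau$.

\smallskip\noindent\emph{Step 1: reduction to one particle.}
We apply Section \ref{cond} with $S=\Lambda\setminus\{i\}$, so that $\E$
is the conditional expectation given $z_i$. Write the marginal of
$\mu_\tau$ in $z_i$ as $m=Z_\tau e^{-\widetilde\phi/h}dz_i$, with a
constant $Z_\tau$. Then
\[
\nabla\widetilde\phi=\E\nabla_i\phi_S,\qquad
\widetilde\phi''=\E\nabla_i^2\phi_S
-h^{-1}\Cov(\nabla_i\phi_S,\nabla_i\phi_S).
\]
By \eqref{weak}, $\nabla_i\phi_S$ satisfies \eqref{loc} with $M=\te$. So
Proposition \ref{cov} shows that $\widetilde\phi$ is admissible for a
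suitable $Z_\tau$. From the same proposition and the formula
$\nabla_i\E u=\E\nabla_iu-h^{-1}\Cov(\nabla_i\phi_S,u)$, we get
\begin{equation}\label{barD}
h\int|\nabla_i\E u|^2dm\le C\cD_\tau(u).
\end{equation}
Using \eqref{l0}, \eqref{resid} and $p_i^+p_i^-\le e^{-\ell_i^2/2h}$, we
see that
\begin{equation}\label{Z}
\int p_i^+p_i^-d\mu_\tau\le\LL Z_\tau,\qquad
Z_\tau\le\LL\Gamma_\tau,\qquad Z_\tau\le\sm\,m(B_\pm).
\end{equation}
By Lemma \ref{site} and \eqref{inwell},
\begin{equation}\label{mass}
\nu(\tau^\pm)=(1+\sm)\,m(B_\pm),\qquad
\int|p_i^\pm-1_{B_\pm}(z_i)|^2d\mu_\tau\le\sm\,m(B_\pm).
\end{equation}

Let $f$ be one of the functions $F_\tau$, $p_i^\pm-1_{B_\pm}(z_i)$. It
satisfies \eqref{loc} with $M=\LL e^{-\ell^0(z_i)^2/2h}$, and
$\int M^2dm\le\LL Z_\tau$ by \eqref{l0}. We write
$\E(fu)=\E f\,\E u+\Cov(f,u)$ and use Proposition \ref{cov}. This gives
\begin{equation}\label{pair}
\Big|\int fu\,d\mu_\tau\Big|^2\le
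C\Big(\int f^2d\mu_\tau+\sm Z_\tau\Big)
\Big(\int(\E u)^2dm+\cD_\tau(u)\Big).
\end{equation}

\smallskip\noindent\emph{Step 2: functions with vanishing averages.}
Suppose that $\int up_i^\pm d\mu_\tau=0$ for both signs. Take
$f=p_i^\pm-1_{B_\pm}(z_i)$ in \eqref{pair}. By \eqref{Z} and
\eqref{mass}, the averages $(\E u)_\pm$ of $\E u$ over $B_\pm$ satisfy
\[
m(B_\pm)(\E u)_\pm^2\le\sm\Big(\int(\E u)^2dm+\cD_\tau(u)\Big).
\]
Then \eqref{one2} and \eqref{barD} give
$\int(\E u)^2dm\le C\cD_\tau(u)$. Now take $f=F_\tau$ in \eqref{pair}.
By \eqref{resid} and \eqref{Z},
\begin{equation}\label{zero}
I_\tau(u)^2\le Ch^N\Gamma_\tau\cD_\tau(u).
\end{equation}
Steps 1 and 2 apply to all smooth $u$ with bounded derivatives.

\smallskip\noindent\emph{Step 3: general functions.}
By \eqref{Z} and \eqref{mass}, the average of $p_i^+$ is $1-\sm$ for
$\mu_{\tau^+}$ and $\sm$ for $\mu_{\tau^-}$. So we can write
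\[
u=t_0+t\,p_i^++u',\qquad t=(1+\sm)\,d(R^*u)(\tau),
\]
with constants $t_0,t$ and with $u'$ as in Step 2. We have $I_\tau(1)=0$
and $I_\tau(p_i^+)=\Gamma_\tau$, and $\cD_\tau(p_i^+)\le C\Gamma_\tau$ by
\eqref{resid}. Hence \eqref{zero} gives
\[
|I_\tau(u)-t\Gamma_\tau|\le
Ch^{N/2}\big(\Gamma_\tau^{1/2}\cD_\tau(u)^{1/2}+|t|\Gamma_\tau\big).
\]
On the other hand $I_\tau(u)^2\le C\Gamma_\tau\cD_\tau(u)$, by the
definition of $I_\tau$, the decay of $\nabla_j\ell_i$ and \eqref{resid}.
Therefore $t^2\Gamma_\tau\le C\cD_\tau(u)$, and
\[
|I_\tau(u)-\Gamma_\tau\,d(R^*u)(\tau)|\le
Ch^{N/2}\Gamma_\tau^{1/2}\cD_\tau(u)^{1/2}.
\]

\smallskip\noindent\emph{Step 4: summation.}
Multiply the last estimate by $|dg(\tau)|$ and sum over $\tau$. Since
$(R\cG g|u)=\sum_\tau\Gamma_\tau\,dg(\tau)\,d(R^*u)(\tau)$ and
$N/2-d=K$, we get \eqref{int1} from \eqref{sumD}. Summing the bounds on
$t^2\Gamma_\tau$ gives the second estimate in \eqref{int2}.

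The matrix $(\nabla_j\ell_i)$ is bounded on $\ell^2$. So \eqref{grad},
Jensen's inequality and \eqref{resid} give
\[
\cD(Rg)\le C\sum_\tau dg(\tau)^2\int e^{-\ell_i^2/h}d\mu_\tau
\le C\cE(g).
\]
The signs are independent conditionally on $z$. The subadditivity of the
variance for product measures and \eqref{Z} therefore give
\[
\|g\|^2-\|Rg\|^2\le\sum_\tau dg(\tau)^2\int p_i^+p_i^-d\mu_\tau
\le\LL\cE(g).
\]
Finally, $\|u\|^2-\|R^*u\|^2$ is the $\nu$-average of the variance of $u$
for $\mu_\sigma/\nu(\sigma)$. By Lemmas \ref{dob} and \ref{site} with
$S=\Lambda$, it is at most $\LL\cD(u)$.
\end{proof}

\section{The small eigenvalues and the semigroup}\label{asy}

Let $\lambda_0(P)\le\lambda_1(P)\le\dots$ be the eigenvalues of $P$ with
real part $<\gamma/2$, and let $0=\lambda_0(\cG)<\lambda_1(\cG)\le\dots$
be those of $\cG$. They are repeated according to multiplicity, and both
lists are continued by $+\infty$.

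Suppose first that $\lambda=\lambda_k(P)\le2e^{-\delta/h}$. Let
$u\in\cF_\lambda$ with $\|u\|=1$, and put $g=R^*Ju$. By Proposition
\ref{krein}, $\cD(Ju)\le C\lambda$, so $1\ge\|g\|^2\ge1-\LL\lambda$ by
\eqref{int3}. Since $(PRg|Ju)=(Rg|JPu)$, \eqref{int1} gives
\[
\cE(g)=(R\cG g|Ju)\le\lambda(1+C\lambda)
+Ch^K\lambda^{1/2}\cE(g)^{1/2}.
\]
Thus $\cE(g)\le(1+Ch^K)\lambda\|g\|^2$ on a space of dimension at least
$k+1$. By the min-max principle,
\begin{equation}\label{low}
\lambda_k(\cG)\le(1+Ch^K)\lambda_k(P).
\end{equation}

Suppose next that $0<\lambda=\lambda_k(\cG)\le2e^{-\delta/h}$. Let $g$ be
a unit vector in the span of the first $k+1$ eigenfunctions of $\cG$, and
put $u=e^{-P}Rg$. By \eqref{int1}, for every $f$,
\[
|(Pu|f)|=|(PRg|e^{-P^*}f)|\le\lambda\|f\|
+Ch^K\lambda^{1/2}\cD(e^{-P^*}f)^{1/2}.
\]
With \eqref{reg1} this gives $\|Pu\|\le Ch^K\lambda^{1/2}$. For $f=Ju$ we
have $\cD(e^{-P^*}f)=\cD(e^{-2P}Rg)\le C\lambda$ by \eqref{reg1} and
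\eqref{int2}, so
\[
[Pu,u]\le(1+Ch^K)\lambda .
\]
Moreover $[u,u]\ge1-\LL\lambda$, by Lemma \ref{reg}, \eqref{int2} and
\eqref{int3}. Hence these functions $u$ span a space of dimension $k+1$
on which \eqref{count} holds with $(1+C'h^K)\lambda$ in place of
$\lambda$, if $C'$ is large. Proposition \ref{krein} gives
\begin{equation}\label{up}
\lambda_k(P)\le(1+C'h^K)\lambda_k(\cG).
\end{equation}

We turn to the semigroups. By Duhamel's formula,
\[
\big(e^{-P}(Re^{-s\cG}-e^{-sP}R)g\big|f\big)=
\int_0^s\big((PR-R\cG)e^{-r\cG}g\big|e^{-(s-r+1)P^*}f\big)dr .
\]
This is $\OO(h^K)\|g\|\|f\|$, by \eqref{int1}, \eqref{reg2} and
$\int_0^\infty\cE(e^{-r\cG}g)dr\le\|g\|^2/2$. We remove the factor
$e^{-P}$ by means of \eqref{reg3} and \eqref{int2}, and obtain
\begin{equation}\label{semi}
\|e^{-sP}Rg-Re^{-s\cG}g\|\le C\big(h^K\|g\|+\cE(g)^{1/2}\big),\qquad
s\ge0 .
\end{equation}
The same holds for $P^*=JPJ$, since $\|(1-J)Rg\|^2\le C\cE(g)$.

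Let $\|f\|=1$ and $t\ge e^{\delta/h}$. By \eqref{reg2} there is
$s\in[1,t/2]$ with $\cD(e^{-sP}f)\le C/t$. Put $g=R^*e^{-sP}f$. Since
$0\le RR^*\le1$, \eqref{int2} and \eqref{int3} give
\[
\|e^{-sP}f-Rg\|^2+\cE(g)\le\LL/t .
\]
So \eqref{semi} gives
$e^{-tP}f=Re^{-(t-s)\cG}R^*e^{-sP}f+\OO(h^K)$. On the other hand,
$\cE(e^{-(t-s)\cG}g')\le\|g'\|^2/t$ for all $g'$. Hence \eqref{semi} for
$P^*$ shows that
\[
e^{-sP^*}Re^{-(t-s)\cG}=Re^{-t\cG}+\OO(h^K)
\]
in norm. Taking adjoints, we conclude that
$e^{-tP}f=Re^{-t\cG}R^*f+\OO(h^K)$.

Together with Propositions \ref{krein} and \ref{laplace}, this proves our
main result.

\begin{theo}\label{main}
Assume Hypothesis {\rm\ref{hyp}}, and let $\gamma>0$, $K\ge1$ and
$\delta>0$. There exist $\epsilon_0,h_0,C>0$ such that the following
holds for every finite $\Lambda\subset\mathbf Z^d$, all
$|\epsilon|\le\epsilon_0$ and all $0<h\le h_0$. Let $\cG$ be the spin
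flip generator with the rates \eqref{rates}, and let $R$ be given by
\eqref{R}.

\smallskip\noindent{\rm a)} $\cG$ is reversible for $\nu$. Its rates
satisfy $|c_i(\sigma)/k_i(\sigma)-1|\le Ch$, where $k_i(\sigma)$ is the
Eyring-Kramers rate \eqref{EK}, and they have the uniform expansion
\eqref{exp}.

\smallskip\noindent{\rm b)} The spectrum of $P$ in $\Re\zeta<\gamma/2$
consists of real semisimple eigenvalues. For every $k$ such that
$\min(\lambda_k(P),\lambda_k(\cG))\le e^{-\delta/h}$, both numbers are
finite and
\[
|\lambda_k(P)-\lambda_k(\cG)|\le Ch^K\lambda_k(\cG).
\]

\noindent{\rm c)} For all $t\ge e^{\delta/h}$,
\[
\|e^{-tP}-Re^{-t\cG}R^*\|_{L^2(\mu)\to L^2(\mu)}\le Ch^K .
\]
\end{theo}

When $\Lambda$ is one point, $\lambda_1(\cG)=c(+)+c(-)$, and we recover
the expansion of \cite{HHS1} for the operator \eqref{P}. For large
$\Lambda$ we do not claim b) and c) with the uncorrected rates $k_i$,
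since a slow mode may involve more than $1/h$ flips, over which the
corrections in \eqref{exp} accumulate. The next section treats a case in
which the $k_i$ suffice for the spectral gap.

\section{The case of unequal wells}\label{uneq}

Assume now that $U(a_+)>U(a_-)$, and take $K=1$, $\delta=|U(a_+)|/2$. We
identify $\sigma$ with $A=\{i;\,\sigma_i=+\}$, and let $n_i$ be the
indicator function of $\{\sigma_i=+\}$. Put
\[
k_0=e^{U(a_+)/h},\qquad
\lambda_*=\min_{A\ne\emptyset}\sum_{i\in A}c_i(A).
\]
By \eqref{crit}, $V(x_\tau)-V(x_{\tau^\pm})=-U(a_\pm)+\OO(\te)$. So
Proposition \ref{laplace} gives
\begin{equation}\label{size}
k_0/\LL\le c_i(A)\le\LL k_0\quad(i\in A),\qquad
c_i(A)\le\sm k_0\quad(i\notin A).
\end{equation}
In particular $k_0/\LL\le\lambda_*\le\LL k_0$. By reversibility, the
conditional $\nu$-probability that $\sigma_i=+$, given the other signs,
is $\sm$.

\begin{lemma}\label{local}
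If $|i-j|\ge r:=h^{-2}$, then
$|c_i(\sigma^j)/c_i(\sigma)-1|\le e^{-|i-j|/C}$.
\end{lemma}

\begin{proof}
Let $\E$ refer to $\mu_\sigma/\nu(\sigma)$. Put
$f=\gamma h|\nabla_yp_i^+|^2/p_i^{\sigma_i}$ and
$u=p_j^{-\sigma_j}/p_j^{\sigma_j}$. Then $c_i(\sigma)=\E f$ and
$c_i(\sigma^j)=\E(fu)/\E u$. Since the $\ell_k$ are bounded,
\[
\Lip_kf\le e^{C/h}e^{-|i-k|/C},\qquad\Lip_ku\le e^{C/h}e^{-|j-k|/C},
\]
and $\E f,\,\E u\ge e^{-C/h}$. Lemma \ref{dob} gives
$|\Cov(f,u)|\le e^{C/h}e^{-|i-j|/C}$, and the result follows.
\end{proof}

Thus changing all the signs outside $Q(i,r)$ multiplies $c_i$ by
$1+\sm$.

For an upper bound on $\lambda_1(\cG)$, let $A$ realize $\lambda_*$ and
put $g=\prod_{i\in A}n_i$. Then $\cE(g)=\sum_{i\in A}\nu(c_ig)$, and the
variance of $g$ is $(1-\sm)\nu(g)$. Conditionally on $g=1$, the
probability of a $+$ sign in $Q(i,r)\setminus A$ is $\sm$. By
\eqref{size} and Lemma \ref{local}, $\nu(c_ig)=(1+\sm)c_i(A)\nu(g)$.
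Hence
\[
\lambda_1(\cG)\le(1+\sm)\lambda_* .
\]

For the lower bound we use a commutator argument of Bochner type. Let
$1-\pi_i$ be the conditional expectation given all signs but $\sigma_i$.
Then
\[
\cG=\sum_j\cG_j,\qquad\cG_j=(c_j(\sigma)+c_j(\sigma^j))\,\pi_j\ge0 .
\]
For fixed values of the other signs, $\pi_i$ and $n_i$ are orthogonal
projections of rank one in a plane. The squared norm of their difference
is the conditional probability that $\sigma_i=+$. So
\begin{equation}\label{proj}
\|\pi_i-n_i\|=\sm,\qquad\|\cG_j-c_jn_j\|\le\sm k_0 .
\end{equation}

Let $T_{ij}=\pi_i\cG_j-\cG_j\pi_i$, so that $T_{ii}=0$. By \eqref{proj},
$\|T_{ij}\|\le\sm k_0$. For $|i-j|\ge r$, Lemma \ref{local} gives
$\|T_{ij}\|\le k_0e^{-|i-j|/C}$. Indeed, $T_{ij}$ acts only on the two
signs $\sigma_i,\sigma_j$, whose four values have weights comparable
within $e^{C/h}$, and it would vanish if the rates at each of the two
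sites were independent of the sign at the other one.

Moreover, $T_{ij}$ annihilates the functions that are independent of
$\sigma_i$ and $\sigma_j$. On their orthogonal complement we have
$\pi_i+\pi_j\ge1/2$, by comparison with $n_i+n_j$. Hence
\[
\|T_{ij}g\|\le2\|T_{ij}\|\,(\|\pi_ig\|+\|\pi_jg\|).
\]
Let $\cG g=\lambda g$ with $g$ non-constant, and put $g_i=\pi_ig$. Then
$\lambda g_i=\cG g_i+\sum_jT_{ij}g$. Taking the scalar product with
$g_i$ and summing over $i$, we get
\begin{equation}\label{boch}
(\lambda+\sm k_0)\sum_i\|g_i\|^2\ge\sum_i\cE(g_i).
\end{equation}

By \eqref{size}, there is an integer $M\le\LL$ that exceeds all
quotients $c_j(A)/c_k(A')$ with $j\in A$, $k\in A'$. Put
$Q_i=Q(i,(M+1)r)$, so that $\#Q_i\le\LL$. We claim that
\begin{equation}\label{shell}
\sum_{j\in A\cap Q_i}c_j(A)\ge(1-\sm)\lambda_*\quad\text{if }i\in A .
\end{equation}
Consider the shells $Q(i,(m+1)r)\setminus Q(i,mr)$, $1\le m\le M$. If $A$
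meets all of them, the sum has at least $M$ terms, and so it exceeds
$c_i(\{i\})\ge\lambda_*$. If $A$ misses the shell of index $m$, put
$A'=A\cap Q(i,mr)$. Then $c_j(A)=(1+\sm)c_j(A')$ for $j\in A'$ by Lemma
\ref{local}, and \eqref{shell} follows again.

From \eqref{proj} and \eqref{shell}, and since
$\|n_ig_i\|\ge(1-\sm)\|g_i\|$,
\[
\cE(g_i)\ge\sum_{j\in Q_i}(\cG_jg_i|g_i)
\ge\sum_{j\in Q_i}(c_jn_jg_i|g_i)-\sm k_0\|g_i\|^2
\ge(1-\sm)\lambda_*\|g_i\|^2 .
\]
With \eqref{boch} and the upper bound, this gives
$\lambda_1(\cG)=(1+\sm)\lambda_*$. This is smaller than $e^{-\delta/h}$,
so Theorem \ref{main} applies, and we have proved:

\begin{theo}\label{gap}
Assume Hypothesis {\rm\ref{hyp}} and $U(a_+)>U(a_-)$, and let $\gamma>0$.
There exist $\epsilon_0,h_0>0$ such that for every finite non-empty
$\Lambda\subset\mathbf Z^d$, all $|\epsilon|\le\epsilon_0$ and all
$0<h\le h_0$, the eigenvalue $0$ of $P$ is simple, and the spectral gap
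of $P$ is the real eigenvalue
\[
\lambda_1(P)=(1+\OO(h))\min_{\emptyset\ne A\subset\Lambda}\
\sum_{i\in A}k_i(A).
\]
Here $k_i(A)$ is the Eyring-Kramers rate \eqref{EK}, and the error is
uniform in $\Lambda$ and $\epsilon$.
\end{theo}

\end{document}
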